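# Deterministic Shared Memory with Almost Logarithmic Slowdown

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulating a shared memory on a network of bounded degree is a basic problem of parallel computing. With $n$ nodes and polynomially many variables, randomized simulations need $O(\log n)$ time per PRAM step. The best deterministic bound has been $O(\log^2 n/\log\log n)$ for more than thirty years. It is optimal if every copy of a variable is updated by its own message, and it has been open whether this assumption is needed. We show that it is: we give a deterministic simulation with worst-case slowdown $O(\log n\,(\log\log n)^2)$. If each node runs $v\ge\log^{\varepsilon}n$ processors, the slowdown is $O(v\log n)$, which is optimal for indivisible words. Like the earlier deterministic schemes, ours uses a fixed memory map whose existence is proved probabilistically.

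## 1 Introduction

Parallel algorithms are easiest to design for a shared memory, but large machines consist of nodes with private memories and few links. The cost of bridging this difference is the *slowdown*, the time that an $n$-node network of bounded degree needs to simulate one step of an $n$-processor PRAM with $m$ variables. The diameter gives the lower bound $\Omega(\log n)$, and random hashing matches it [13, 21]. A deterministic simulation cannot hide where a variable is stored. It therefore keeps many copies of each variable and has to pay for updating them.

**Related Work.** Mehlhorn and Vishkin introduced copies for this problem [19]. Upfal and Wigderson showed that it suffices to access a majority of $O(\log m)$ copies placed by an expanding map [22]. For polynomial $m$, Alt et al. obtained slowdown $O(\log n)$ on the complete network and $O(\log^2 n)$ on a bounded-degree network [3]. Herley and Bilardi improved the latter bound to $O(\log m\log n/\log\log n)$ [11]. To our knowledge, this is still the best bound for $m\ge n^{1+\varepsilon}$. Faster simulations are known for small memories [10]. The schemes in [22, 3, 11] use non-constructive memory maps.

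Alt et al. [3] and Karlin and Upfal [13] proved the lower bound $\Omega(\log^2 n/\log\log n)$, and Herley and Bilardi extended it to match their simulation. These lower bounds assume *point-to-point* communication, in which a separate message is sent for each copy that is updated. For meshes, lower bounds without this assumption are known [20], and splitting messages on their way is known to help [12]. For general bounded-degree networks, it has remained open whether any deterministic simulation can beat the point-to-point bound.

**Our Contribution.** We answer this question and determine the slowdown for polynomial $m$ to be $\log^{1+o(1)}n$. More precisely, we obtain slowdown $O(\log m\,(\log\log n)^2)$, and $O(v\log m)$ with $v\ge\log^\varepsilon n$ processors per node (Theorem 8 and Corollary 9). For $v=1$, a factor of $(\log\log n)^2$ remains between the upper and lower bounds.

Our scheme resembles the multi-level approach that Kurpicz, Mehnert, Sanders, and Schimek use for string sorting [15], following Axtmann et al. [5]. They replace one direct exchange among $p$ processors by $k$ levels. This multiplies the communication volume by $k$ and lowers the latency to about $kp^{1/k}$. Their Bloom filter forwards hashed queries hop by hop under a load invariant, and they switch to sorting when few queries remain. We make a similar switch for memory requests.

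- While many requests are pending, each is one packet that visits its copies hop by hop. The copies lie on a walk that multiplies group elements from the left. Packets avoid each other by multiplying from the right. Since the two operations commute, a displaced packet can keep following its walk and return to it later (Theorem 4).
- The last requests are scheduled by sorting, in $k$ levels of load reduction. This multiplies the number of copies by $k$ and lowers the number of sorting rounds to about $k(\log n)^{1/k}$ (Theorem 7).

We also use the majority rule and peeling [22], the hitting property of expander walks [2], and the left-right Cayley graphs known from locally testable codes [6]. Taking a union bound over all request sets goes back at least to [22] and also underlies recent work on deterministic routing [23, 9]. Peeling is accelerated by graph exponentiation [17] with growing space budgets [4]. Ghaffari and Grunau solve a related orientation problem by a different form of exponentiation [8].

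## 2 Preliminaries

**Machine Model and Communication Primitives.** The network is synchronous and has $n$ nodes of constant degree. In one time unit, a node performs one word operation or local memory access and exchanges one word with its neighbors. A word can hold an address or the value of a variable. As in [22, 3, 11], the simulation is non-uniform: nodes may read fixed tables, such as the memory map, that do not depend on the simulated program or its input.

Each node runs $v\le n$ processors of a priority CRCW PRAM. The simulation is on-line, so each step is finished before the next one is revealed. We assume $n\le m\le 2^{(\log n)^{O(1)}}$ and that $n$ is sufficiently large. Logarithms are binary.

*Table 1: Notation.*

| Machine | | Simulation | |
|---|---|---|---|
| $n$ | number of nodes | $N$ | number of virtual nodes |
| $v$ | processors per node | $k$ | levels, $1\le k\le\lceil\log\log n\rceil$ |
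| $m$ | number of variables | $R$ | copies per variable |
| $\ell$ | $\lceil\log m\rceil$ | $s$ | $4\ell$ |

We use $N=\Theta(n)$ virtual nodes and assign $O(1)$ of them to each real node. From now on, *node* means virtual node.

**Theorem 1** (Leighton [16], based on [1]). *There is an $N$-node network of bounded degree that sorts $N$ items in time $O(\log N)$ by a fixed schedule of moves and compare-exchange operations.*

Our network contains this one, a path through the nodes $0,\dots,N-1$, and a complete binary tree whose leaves are the nodes in this order, padded to a power of two. Each node hosts $O(1)$ tree vertices.

By replacing comparators with merges of sorted lists [14, Section 5.3.4], we can sort $u\le n^{O(1)}$ items per node in time $O(u\log n)$. The tree provides segmented prefix operations. Hence we can also answer $uN$ *lookups* in a set of $uN$ records in time $O(u\log n)$: sort queries and records together, copy each record to its queries, and sort back. In particular, this routes any set of messages in which each node sends and receives at most $u$.

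**Copies and the Majority Rule.** Every variable has $R$ copies, each consisting of a value and a time stamp. A request is *served* once it has accessed more than $R/2$ copies. A write stores its value and the current step number. A read returns the most recent value it has seen. Since two majorities intersect, reads are correct [22].

**Algorithmic Building Blocks.** We need the following consequence of Selberg's theorem.

**Theorem 2** (see [18, Section 4.4]). *For odd primes $p$, the Cayley graphs of $\mathrm{SL}_2(\mathbb F_p)$ with generators $\left(\begin{smallmatrix}1&\pm1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\\pm1&1\end{smallmatrix}\right)$ have a spectral gap bounded below by a positive absolute constant.*

Let $\Gamma$ be one of these groups and $N=|\Gamma|$. Making the random walk lazy and taking a constant power gives a multiset $A\subseteq\Gamma$ of constant size $a$. It contains the identity, is closed under inversion, and its walk has nontrivial eigenvalues of absolute value at most $1/4$. This holds for both left and right multiplication, because inversion exchanges the two walks.

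We identify the nodes with $\Gamma$ and add all edges $\{y,gy\}$ and $\{y,yg\}$ with $g\in A$. This completes the network.

If $M$ is the transition matrix for $t$ steps of either walk, then every vector $f\ge0$ satisfies

$$\|Mf\|_2^2\le \frac{\|f\|_1^2}{N}+16^{-t}\|f\|_2^2. \tag{1}$$

For $t=1$ and the indicator vector of a set $W$, Cauchy–Schwarz gives $|W|^2\le|WA|\,(|W|^2/N+|W|/16)$. Therefore

$$|WA|\ge2|W|\qquad\text{if }|W|\le N/4. \tag{2}$$

Let $\operatorname{dist}(y,y')$ be the least number of *right* multiplications by elements of $A$ that take $y$ to $y'$. Every entry of $M$ is at least $1/N-4^{-t}$, so all distances are at most $\lceil\log N\rceil\le2\ell$. Left multiplication preserves distances:

$$\operatorname{dist}(gy,gy')=\operatorname{dist}(y,y'). \tag{3}$$

We now fix the constants. For $0<\delta<1$, let $b$ be the least integer with $a\,16^{-b}\le\delta^2/16$, and let $h=\lceil\log(2a^{b+1}/\delta)\rceil$. Since $h=O(\log(1/\delta))$ as $\delta\to0$, we can fix $\delta$ with

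$$32\,\delta\,(h+1)\le1. \tag{4}$$

By Bertrand's postulate, we can choose $\Gamma$ with $16n/\delta^2\le N=O(n)$. Finally, let $R=\lceil18/\delta^3\rceil\,k\ell$. Note that $R\ge16k\ell$ and $\log R=O(\log\log n)$.

## 3 Multi-Hop Memory Access

We process the reads of a PRAM step first and its writes afterwards. Both use the following scheme.

**Initialization:** Sort the requests and keep one per variable. For writes, keep the one of highest priority.

**Dense Phase:** While more than $N/(32R^2)$ requests are pending, serve at least half of them by sweeps (Section 3.2).

**Sparse Phase:** Choose a majority of copies for each remaining request and access these copies directly (Section 4).

In the end, the processors obtain their answers by lookups.

### 3.1 Placement of the Copies

For every variable $x$, choose a uniform node $c_0(x)$ and *labels* $g_1(x),\dots,g_R(x)$. Each label is a product of $b$ uniform elements of $A$, and all choices are independent. Copy $i$ of $x$ is stored on node

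$$c_i(x)=g_i(x)\,c_{i-1}(x),\qquad 1\le i\le R.$$

Copies with different indices count as different even if they share a node. The randomness only serves to show that a good map exists. We fix one map in Section 4.3.

We divide the path into *banks*, which are intervals of between $2R$ and $4R$ nodes. Although consecutive copies are close to each other, only few variables concentrate in a small set of banks. The proof of the following lemma is in Appendix A.

**Lemma 3.** *With probability at least $1-2/m$, the following holds for every set $S$ of at most $N/(32R^2)$ banks: at most $|S|$ variables have $s$ or more copies in $S$.*

### 3.2 Sweeps

A *sweep* handles requests for a set $X$ of $j\le n$ distinct variables. Each request is one packet of $O(1)$ words. It holds the variable, a value with its time stamp, the number of copies accessed, and a *clock*, which is initially $0$. The packets start on the nodes $0,\dots,j-1$, ordered by variable.

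The sweep has $R$ rounds. Between rounds, every node holds at most one packet. A round consists of three steps.

1. **Choosing a Target:** Consider the packet for $x$, with clock $i$, on node $y$. Its *distance* is $\varphi=\operatorname{dist}(y,c_i(x))$. Let $e$ be the first element of $A$ with $\operatorname{dist}(ye,c_i(x))=\max(\varphi-1,0)$. The *target* of the packet is
$$w=g_{i+1}(x)\,y\,e.$$
By (3), we have $\operatorname{dist}(w,c_{i+1}(x))=\max(\varphi-1,0)$.

2. **Reservation:** All occupied nodes are reserved. We then go through the elements $u\in A^h$ in a fixed order, starting with the identity. Every packet not yet accepted asks for the node $wu$. Every unreserved node that is asked accepts the packet with the smallest variable and becomes reserved.

3. **Move and Access:** Every accepted packet moves to the node that accepted it and increments its clock to $i+1$. If this node is $c_{i+1}(x)$, the packet accesses copy $i+1$. The other packets are *stuck* and keep their nodes and clocks. All reservations are then cleared.

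A packet sends $O(1)$ messages per round, each over at most $b+1+h$ edges. As the degree is bounded, every edge carries $O(1)$ messages. Thus a round takes constant time, and a sweep takes time $O(R)$.

A packet that obtains its target gets one step closer to its walk, unless it is already there. Any other packet increases its distance by at most $h$. The labels scatter the targets, so that most packets obtain theirs in most rounds. In Appendix B, we show that this fails with a probability small enough for a union bound over all request sets.

**Theorem 4** (Sweeps). *With probability at least $1-2/m$, the following holds for every set $X$ of variables with $9/\delta^3\le|X|\le n$: the sweep for $X$ serves at least half of its requests.*

An unserved write may have changed some copies. This is harmless, because it is completed later in the same step with the same value and time stamp.

### 3.3 Running Time of the Dense Phase

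Suppose that $J>N/(32R^2)$ requests are pending. In one *pass*, we split them evenly into $\lceil J/n\rceil$ batches and run a sweep for each batch. Every batch has at least $\min(J,\lfloor n/2\rfloor)\ge9/\delta^3$ requests, so the pass at least halves $J$. Including the placement of the packets, it takes time $O(\lceil J/n\rceil R)$.

Initially $J\le vn$. Hence there are $O(\log v+\log R)$ passes with $O(v+\log R)$ sweeps in total. Each sweep leaves at most one answer on each node. Initialization, the dense phase, and the return of the answers therefore take time

$$O\big(R\,(v+\log R)\big)=O\big(k\log m\,(v+\log\log n)\big). \tag{5}$$

## 4 Multi-Level Load Reduction

Finishing by sweeps could take another $\Theta(\log n)$ passes. We therefore change the method once the pending set $X$ has at most $N/(32R^2)$ variables.

Consider the bipartite multigraph between $X$ and the banks that has one edge per copy. It has at most $N$ edges, so the network can store it. The *load* of a bank is its degree. We will delete fewer than $R/2$ edges at each variable so that all loads drop to at most $2R$. Throughout this section, the memory map has the property in Lemma 3.

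### 4.1 Peeling

Let $G$ be a subgraph of this multigraph, and let $K\ge2R$ be the desired load. Starting with $X_0=X$, define in $G$

$$\begin{aligned}
S_t&=\{\text{banks with more than }K\text{ edges to }X_t\},\\
X_{t+1}&=\{x\in X: x\text{ has at least }s\text{ edges to }S_t\}.
\end{aligned}$$

Both rules are monotone and $X_1\subseteq X_0$, so both sequences are decreasing. Counting edges gives $|S_t|\le|X_t|R/K$, and Lemma 3 gives $|X_{t+1}|\le|S_t|$. Thus

$$|X_t|\le N\,(R/K)^t. \tag{6}$$

The *exit time* of $x$ is the index $t$ with $x\in X_t\setminus X_{t+1}$. A variable with exit time $t$ deletes its edges to $S_t$. There are fewer than $s$ of these.

Now fix a bank, and let $t$ be the first index for which it is not in $S_t$. All variables with exit time less than $t$ delete their edges to it. Its remaining edges lead to $X_t$, so there are at most $K$. This proves the following lemma.

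**Lemma 5.** *Peeling deletes fewer than $s$ edges at each variable and leaves every bank with load at most $K$.*

Given the exit times, the deletions take time $O(\log n)$. Indeed, a bank is in $S_t$ exactly if more than $K$ of its edges belong to variables with exit time at least $t$. So it suffices to sort the edges by bank and exit time.

### 4.2 Exit Times via Doubling

Computing $X_{t+1}$ from $X_t$ directly takes time $O(\log n)$. As variables drop out, we use the free nodes to perform many such rounds at once.

Let $\Delta\ge R$ be a power of two that bounds the loads in $G$, and let

$$\gamma=\left\lceil\frac{3\log\Delta}{\log(K/R)}\right\rceil.$$

By (6), we have $|X_{\gamma r}|\le N/\Delta^{3r}$ for every integer $r\ge1$. This leaves room to list, for each remaining variable, its walks in $G$ of length up to $2r$. With these lists, the binary tree performs $r$ rounds in time $O(\log n)$. After $\gamma$ such jumps, there is room to double $r$. Appendix C gives the details.

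**Lemma 6.** *All exit times can be computed in time $O(\gamma\log n\log\log n)$.*

### 4.3 Overall Running Time

Reducing the load from $N$ to $2R$ in a single level would give $\gamma=\Theta(\log n)$. We spread this reduction over several levels. Let $z=\lceil(\log N)^{1/k}\rceil$, let $\Delta_0$ be the least power of two that is at least $R^2$, and let $\Delta_i=\Delta_0^{z^i}$. Then $\Delta_k\ge N$ bounds the initial loads.

**1. The $k$ Levels.** For $i=k,\dots,1$, we peel the current graph with $\Delta=\Delta_i$ and $K=\Delta_{i-1}$, skipping the level if $K\ge N$. Since $K/R\ge\sqrt K$, we have $\gamma\le6z$.

**2. Final Reduction.** We peel once more with $\Delta=\Delta_0$ and $K=2R$. Here $\gamma=O(\log\log n)$. In total, every variable has lost fewer than $(k+1)s\le8k\ell\le R/2$ edges, so it keeps a majority.

**3. Access.** We create one message per remaining edge. Each bank receives at most $2R$ messages, which we route to distinct nodes of that bank in time $O(\log n)$. They circulate along the path of the bank and reach their copies in time $O(R)$. Sorting the replies and taking the most recent value per variable costs another $O(\log n)$.

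By Lemma 6, the reductions take time $O((kz+\log\log n)\log n\log\log n)$. We have $z=O((\log n)^{1/k})$ and $k(\log n)^{1/k}\ge\ln\log n$. This yields the following theorem.

**Theorem 7** (Multi-Level Load Reduction). *Requests for at most $N/(32R^2)$ distinct variables can be served in time $O(R+k(\log n)^{1+1/k}\log\log n)$.*

A random memory map has the properties in both Lemma 3 and Theorem 4 with probability at least $1-4/m$. We fix such a map. Both properties hold for all request sets, including those chosen with knowledge of the map, and the simulation makes no random choices.

It remains to keep the time stamps short. At the end of step $\tau$, a single packet traverses the walk of variable $\tau\bmod m$ twice. It first finds the most recent value and then writes it to all copies with stamp $\tau$. This takes time $O(R)$. No stamp becomes more than $m$ steps old, so stamps can be stored modulo $2m$.

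Together with (5) and Theorem 7, this gives our main result.

**Theorem 8.** *Let $n\le m\le2^{(\log n)^{O(1)}}$, $1\le v\le n$, and $1\le k\le\lceil\log\log n\rceil$. There are an $n$-node network of bounded degree and a memory map with $O(k\log m)$ copies per variable such that every step of a priority CRCW PRAM with $vn$ processors and $m$ variables is simulated deterministically and on-line in worst-case time*

$$O\Big(\underbrace{k\log m\,(v+\log\log n)}_{\text{sweeps}}+\underbrace{k\,(\log n)^{1+1/k}\log\log n}_{\text{load reduction}}\Big).$$

The choices $k=\lceil\log\log n\rceil$ and $k=\lceil2/\varepsilon\rceil$ give the two ends of the trade-off.

**Corollary 9.** *For $v=1$, the slowdown is $O(\log m\,(\log\log n)^2)$. For every constant $\varepsilon>0$ and $v\ge\log^\varepsilon n$, it is $O(v\log m)$.*

For polynomial $m$, the first bound is within a factor $O((\log\log n)^2)$ of the diameter bound. The second is optimal if values travel as indivisible words. To see this, note that every bounded-degree network has a permutation of its nodes with average distance $\Omega(\log n)$. Sending $v$ values per node according to this permutation requires $\Omega(vn\log n)$ transmissions over $O(n)$ links.

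## 5 Conclusion and Future Work

The lower bound $\Omega(\log^2n/\log\log n)$ for deterministic shared memory does not hold without the point-to-point assumption. For polynomial memories, a deterministic simulation comes within a factor $O((\log\log n)^2)$ of the randomized optimum. With $\log^\varepsilon n$ processors per node, it meets the bandwidth bound for indivisible words.

We do not know whether slowdown $O(\log n)$ is possible for $v=1$. Both phases of our algorithm would have to be improved for this. It would also be useful to find an explicit memory map with a short description. Finally, our constants are large, and we make no claim of practical efficiency.

## A Placement of the Copies

Let $P$ be the transition matrix for left multiplication by a random label. It is symmetric, and its nontrivial eigenvalues have absolute value at most $4^{-b}\le1/4$.

**Lemma 10.** *Let $U$ be a set of $\mu N$ nodes with $\mu\le1/(8R)$. A fixed variable has at least $s$ copies in $U$ with probability at most $2^{-s}$.*

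*Proof.* Let $\Pi$ be the coordinate projection onto $U$. The matrix $P^t$ is the sum of the matrix with all entries $1/N$ and a matrix of norm at most $4^{-t}$. Hence $\|\Pi P^t\Pi\|\le\mu+4^{-t}$.

Fix indices $i_1<\dots<i_s$, with gaps $t_q=i_{q+1}-i_q$. The walk starts in the uniform distribution, so these copies all lie in $U$ with probability

$$\frac1N\,\mathbf 1_U^{\top}\Big(\prod_{q=1}^{s-1}\Pi P^{t_q}\Pi\Big)\mathbf 1_U\le\mu\prod_{q=1}^{s-1}\big(\mu+4^{-t_q}\big).$$

Summing over $i_1$ and all gaps in $\{1,\dots,R\}$ gives at most $R\mu\,(R\mu+1/3)^{s-1}\le2^{-s}$. ∎

*Proof of Lemma 3.* The claim is trivial for $S=\emptyset$. A set of $\sigma\le N/(32R^2)$ banks contains at most $4R\sigma\le N/(8R)$ nodes, so Lemma 10 applies to it. The walks of different variables are independent. The probability that some $\sigma$ variables each have at least $s$ copies in some common set of $\sigma$ banks is therefore at most

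$$N^\sigma m^\sigma2^{-s\sigma}\le2^{(2\ell+\ell-4\ell)\sigma}=2^{-\ell\sigma}.$$

The sum over $\sigma\ge1$ is at most $2/m$. ∎

## B Analysis of a Sweep

Fix a set $X$ of $j\le n$ variables. The movement of the packets depends only on $X$ and the memory map. We say that a packet *misses* in a round if it is not accepted by its target. In particular, stuck packets miss.

**Lemma 11.** *For every memory map, at most $\delta j$ packets are stuck in each round.*

*Proof.* Let $W$ be the set of targets of the stuck packets. Every node in $WA^h$ has been asked and is therefore reserved at the end of Step 2. Each packet accounts for at most two reserved nodes, so $|WA^h|\le2j\le N/4$.

Since $A$ contains the identity, the sets $W,WA,\dots,WA^h$ are nested, and (2) applies to each of them. Thus $2^h|W|\le2j$.

The position of a packet is determined by its target, its label, and its element $e$. Hence at most $a^{b+1}$ packets share a target. The number of stuck packets is at most $a^{b+1}\cdot2j/2^h\le\delta j$. ∎

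We reveal the random map as the sweep proceeds. All nodes $c_0(x)$ are revealed at the start, and a label is revealed when it is first used to form a target. A packet is *fresh* if it was not stuck in the preceding round. In the first round, all packets are fresh.

Condition on everything revealed before a round. This fixes all positions, clocks, and elements $e$, as well as the targets of the packets that are not fresh. The next labels of the fresh packets have not been revealed. They are independent and have their original distribution.

Call a round *bad* if more than $3\delta j$ packets miss in it.

**Lemma 12.** *Conditioned on everything revealed before it, a round is bad with probability at most $\exp(-2\delta^2j/9)$.*

*Proof.* For a node $y'$, let $f(y')$ be the number of fresh packets with $ye=y'$. Positions are distinct, so $f\le a$. It follows that $\|f\|_1\le j$ and $\|f\|_2^2\le aj$. The vector $Pf$ gives the expected number of fresh packets that target each node. By (1) and the choices of $N$ and $b$,

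$$\|Pf\|_2^2\le\frac{j^2}{N}+16^{-b}aj\le\frac{\delta^2j}{8}.$$

Let $Z$ consist of the occupied nodes and the targets of the packets that are not fresh. This is a fixed set of size at most $2j$. Let $Y$ count the fresh packets whose target lies in $Z$ or equals the target of another fresh packet.

By Cauchy–Schwarz, the expected number of fresh packets with a target in $Z$ is at most $\sqrt{2j}\,\|Pf\|_2\le\delta j/2$. By independence, the expected number of ordered pairs of distinct fresh packets with equal targets is at most $\|Pf\|_2^2$. Therefore $\mathbb E[Y]\le\delta j$.

Changing one label changes $Y$ by at most $3$. It can only affect the packet itself, one packet at its old target, and one at its new target. McDiarmid's inequality (see [7]) states that a function of at most $j$ independent variables with differences bounded by $c$ exceeds its mean by more than $\lambda$ with probability at most $\exp(-2\lambda^2/(c^2j))$. Hence

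$$\Pr[Y>2\delta j]\le\exp(-2\delta^2j/9).$$

A fresh packet not counted by $Y$ is the only one that asks for its unoccupied target when $u$ is the identity, so it is accepted there. By Lemma 11, at most $\delta j$ packets are not fresh. Thus at most $Y+\delta j$ packets miss. ∎

**Lemma 13.** *If at most $\delta R$ rounds are bad, then the sweep serves at least half of its requests.*

*Proof.* The total number of misses is at most $R\cdot3\delta j+\delta R\cdot j=4\delta jR$. Hence at least half of the packets miss at most $8\delta R$ times.

Consider such a packet, and let $F$ be its number of misses. Its distance starts at no more than $2\ell$ and grows by at most $h$ per miss. In each of the other $R-F$ rounds, the distance does not grow. The packet either ends that round at distance $0$ and accesses a copy, or its distance drops by one to a positive value. The second case occurs at most $2\ell+hF$ times.

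Different accesses have different clocks and so concern different copies. By (4) and $R\ge16\ell$, their number is at least

$$R-(h+1)F-2\ell\ \ge\ R-\frac R4-\frac R8\ >\ \frac R2.\qquad∎$$

*Proof of Theorem 4.* Let $j\ge9/\delta^3$. By Lemma 12, a fixed set of $\lceil\delta R\rceil$ rounds consists only of bad rounds with probability at most $\exp(-2\delta^3jR/9)$. There are at most $2^R\le\exp(\delta^3jR/9)$ such sets. By Lemma 13, the sweep for $X$ serves fewer than half of its requests with probability at most

$$\exp(-\delta^3jR/9)\le\exp(-2\ell j).$$

There are at most $m^j\le2^{\ell j}$ sets $X$ of size $j$. The total failure probability is thus at most $\sum_{j\ge1}2^{-\ell j}\le2/m$. ∎

## C Exit Times via Doubling

Number the edges at every vertex of $G$ with distinct *ports* from $[\Delta]=\{0,\dots,\Delta-1\}$, using sorting and prefix sums. A variable $x$ and a sequence $\pi\in[\Delta]^{2i}$ describe a walk of length $2i$ from $x$, provided that all its ports exist. Such a walk ends in a variable.

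An array $T_i(x)$, indexed by these sequences in lexicographic order, is *valid at time $t$* if it has two properties.

- Every entry is either $\bot$ or the endpoint of the corresponding walk.
- If the walk exists and all its variables lie in $X_t$, then the entry is not $\bot$.

Since the sets $X_t$ decrease, a valid array stays valid at all later times.

View the entries of $T_i(x)$ as the leaves of a complete $\Delta$-ary tree of height $2i$. A leaf is *true* if its entry lies in $X_t$. A vertex at odd height is true if more than $K$ of its children are true. A vertex at positive even height is true if at least $s$ of its children are true.

**Lemma 14.** *If $T_i(x)$ is valid at time $t$, then the root is true if and only if $x\in X_{t+i}$.*

*Proof.* Each tree vertex corresponds to a sequence of ports starting at $x$. We prove two claims about vertices at height $2q$ by induction on $q$.

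(a) If the vertex is true, then its walk exists and ends in $X_{t+q}$.

(b) If its walk exists, has all its variables in $X_t$, and ends in $X_{t+q}$, then the vertex is true.

For $q=0$, both claims follow from validity.

Consider a true vertex at height $2q+2$. It has at least $s$ true children, and each of them has more than $K$ true children. By (a), the walk of each true child ends in a bank with more than $K$ edges to $X_{t+q}$, that is, in $S_{t+q}$. So the endpoint of the vertex has at least $s$ edges to $S_{t+q}$ and lies in $X_{t+q+1}$.

Conversely, suppose that a vertex at height $2q+2$ satisfies the assumptions of (b). Its endpoint has at least $s$ edges to banks that each have more than $K$ edges to $X_{t+q}$. Since $X_{t+q}\subseteq X_t$, the walks extended by these edges satisfy the assumptions of (b) at height $2q$. The corresponding grandchildren are true, and hence so is the vertex.

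Applying both claims to the root proves the lemma. ∎

*Proof of Lemma 6.* We first compute $X_1,\dots,X_\gamma$ directly, in time $O(\gamma\log n)$. Then we run stages $r=1,2,4,\dots$, stopping as soon as no variable remains. Stage $r$ starts at time $t=\gamma r$ with valid arrays $T_1(x),\dots,T_r(x)$ for all $x\in X_t$.

Each array is stored, one entry per node, at the beginning of its own aligned interval of $\Delta^{2r}$ nodes. By (6), this needs

$$r\,\Delta^{2r}\,|X_{\gamma r}|\le\Delta^{3r}|X_{\gamma r}|\le N$$

nodes. The arrays for the first stage are built by two lookups in the edge list. A stage has two parts.

1. **Jumps.** A lookup marks the entries that lie in $X_t$. Since $\Delta$ is a power of two, each array occupies the leaves of a complete subtree of the network's binary tree. We add up the marks toward the root. After every $\log\Delta$ levels, we replace the sum by the outcome of the appropriate threshold test. This evaluates all arrays simultaneously in time $O(\log n)$. By Lemma 14, we learn $X_{t+1},\dots,X_{t+r}$. We record the new exit times and increase $t$ by $r$. After $\gamma$ jumps, we have $t=2\gamma r$.

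2. **Doubling.** We keep the arrays of the variables in $X_t$ and move them to their new intervals. For $x\in X_t$, $1\le i\le r$, $\pi\in[\Delta]^{2r}$, and $\pi'\in[\Delta]^{2i}$, let $x'=T_r(x)[\pi]$ and set
$$T_{r+i}(x)[\pi\pi']=\begin{cases}T_i(x')[\pi']&\text{if }x'\in X_t,\\ \bot&\text{otherwise.}\end{cases}$$
Every entry other than $\bot$ is the correct endpoint. If all variables of the walk lie in $X_t$, then $x'\in X_t$ and neither of the two entries used is $\bot$. So the new arrays are valid. The old and new arrays each occupy at most $N$ nodes, and $O(1)$ lookups suffice to build the new ones.

A stage takes time $O(\gamma\log n)$. Stage $r$ is only entered if $X_{\gamma r}\ne\emptyset$, which implies $\Delta^{3r}\le N$. Hence there are at most $\log\log N+1$ stages. ∎
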